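\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\def\AA{\mathbb{A}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\SS{\mathbb{S}}
\def\ZZ{\mathbb{Z}}
\newcommand\bG{\mathbf{G}}
\newcommand\bH{\mathbf{H}}
\newcommand\bM{\mathbf{M}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cV{\mathcal{V}}
\newcommand\cX{\mathcal{X}}
\newcommand\fra{\mathfrak{a}}
\newcommand\frg{\mathfrak{g}}
\newcommand\fm{\mathfrak{m}}
\newcommand\frw{\mathfrak{w}}
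\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\SL{\mathrm{SL}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand\sss{\subsubsection}
\newcommand\ph{\varphi}
\newcommand\La{\Lambda}

\title[Quantum unique ergodicity in the depth aspect]{Quantum unique ergodicity on semisimple groups: the depth aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $p$-adic microlocal lifts of arbitrary automorphic vectors of growing level, in any rank and for any prime $p$, and prove that they are invariant under the flow of their frequency. We deduce that on a compact arithmetic quotient, vectors in tempered automorphic representations equidistribute as soon as their level at $p$ exceeds the depth of the representation by an amount tending to infinity. The main tool is a family of explicit central elements in the Hecke algebras of congruence subgroups.
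\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\bG$ be a semisimple group over $\QQ$ and let $\ph$ be an automorphic form of norm one on $\cX=\bG(\QQ)\backslash\bG(\AA)$. The problem of quantum unique ergodicity, which goes back to Rudnick and Sarnak \cite{RS}, asks whether $|\ph|^2dx$ approaches the Haar measure as $\ph$ oscillates faster. For oscillation at the real place, it was solved by Lindenstrauss \cite{Lin} on compact arithmetic surfaces, and by Silberman and Venkatesh \cite{SV1,SV2} for nondegenerate sequences on division algebras of prime degree. These proofs start from a {\em microlocal lift} in the sense of Zelditch \cite{Z}: a refinement of $|\ph|^2dx$ whose limits are invariant under a flow. The invariance comes from the center of the enveloping algebra.

Replacing the real place by a prime $p$ gives the {\em depth aspect} of the problem, in which the level of $\ph$ is a growing power of $p$. For holomorphic newforms this is part of a conjecture of Kowalski, Michel and VanderKam \cite{KMV}, proved by Nelson, Pitale and Saha \cite{NPS} with the triple product formula; see also \cite{Hu}. Nelson \cite{N} defined microlocal lifts in the principal series of $\GL_2(\QQ_p)$ and proved their equidistribution by ergodic theory. The published equidistribution theorems in the depth aspect that we know of all concern forms of $\GL_2$. For a general group there is no triple product formula, and there is no enveloping algebra acting at $p$.

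In this article we treat all simply connected $\QQ$-almost simple groups, all primes $p$ and arbitrary vectors. Let $K_0\supset K_1\supset\cdots$ be principal congruence subgroups of $\bG(\QQ_p)$, and let $e_m$ be the projection to the $K_m$-fixed vectors. For an irreducible representation $\pi$, let $\dep(\pi)$ be the least $m$ such that $\pi^{K_m}\ne0$. Let $\ph_j$ be unit vectors in automorphic representations $\Pi_j$, spherical and tempered outside a fixed finite set of places, and suppose that
\begin{equation}\label{above}
\lim_{j\to\infty}\|e_{\dep(\Pi_{j,p})+d}\,\ph_j\|=0\quad\text{for every } d\ge0 .
\end{equation}
We prove that every limit of $|\ph_j|^2dx$ is a multiple of the Haar measure, and that $|\ph_j|^2dx$ converges to the Haar probability measure if $\cX$ is compact (Theorem \ref{th:que}). Thus mass can concentrate only at levels within a bounded distance of the first level that occurs in the representation. Nothing is assumed about $\Pi_{j,p}$ or about the archimedean components.

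In Section 2 we construct a substitute for the center of the enveloping algebra. If $f$ is a $p$-adic analytic class function with a suitably nondegenerate gradient, a truncation of $\psi(p^{-m}f)$ to a fixed compact set is central in the Hecke algebra of $K_m$ for all large $m$ (Theorem \ref{th:central}). Its precursors are Bernstein's distribution $\psi(\operatorname{tr}g)$ on $\SL_n$ (see \cite{MT}) and the description of depth projectors as Fourier transforms in \cite{BKV}.

In Section 3 we use these elements to define and study the microlocal lift. It decomposes a limit of $|\ph_j|^2dx$ according to a frequency $Y\in\Lie\bG(\QQ_p)$. The piece of frequency $Y=Y_s+Y_n$ is invariant under $\exp(\QQ_pY_n)$ and under the connected center of the centralizer of $Y_s$ (Theorem \ref{th:lift}). This needs neither temperedness nor \eqref{above}.

In Section 4 we show that the pieces with $Y_n\neq0$ are Haar measures. Passing from nilpotent frequencies to Ratner's theorem is an idea used at the real place by Nelson and Venkatesh \cite{NV}; for high $K$-types in a fixed representation of $\SL_2(\RR)$ see Reznikov \cite{Rez}. Closed orbits of proper subgroups are then ruled out with Hecke operators, as in \cite{RS} and \cite{STS}. We do this without an amplifier, so that the size of the subgroup plays no role.

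We do not obtain a rate of convergence, we do not rule out escape of mass when $\cX$ is noncompact, and for semisimple frequencies we prove only invariance.

\section{Central elements in Hecke algebras}

This section is local. We introduce projections to frequencies, and then construct central elements which act on vectors of a given frequency essentially as a translation.

\subsection{Congruence subgroups}
Let $\bG$ be a connected semisimple group over $\QQ_p$. Let $G=\bG(\QQ_p)$ and $\frg=\Lie G$, with Killing form $\ip{\cdot,\cdot}$. Fix a character $\psi$ of $\QQ_p$ with kernel $\ZZ_p$. Fix also a faithful representation $\bG\subset\GL(V)$; eigenvalues of elements of $G$ or $\frg$ are taken in $V\otimes\overline\QQ_p$. For a function $y$ on $G$ we put $y^*(g)=\overline{y(g^{-1})}$, and $\delta_g$ denotes the point mass at $g$.

\sss{The lattice $\La$}
Let $x$ be a special vertex of the building, with stabilizer $K$. Let $\La=p^c\frg_{x,0}$, where $\frg_{x,0}$ is the Moy--Prasad lattice \cite{MP} and $c$ is large. Then
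\begin{equation}\label{bch}
\log(\exp Z\exp Z')\equiv Z+Z'\bmod p^{n+n'+1}\La\qquad(Z\in p^n\La,\ Z'\in p^{n'}\La)
\end{equation}
for $n,n'\geq 0$, and the sets $K_n=\exp(p^n\La)$ are open normal subgroups of $K$. The exponential map carries additive Haar measure to Haar measure on $K_0$.

Let $e_m$ be the Haar probability measure of $K_m$, and let $\cH_m$ be the algebra of compactly supported bi-$K_m$-invariant functions on $G$. For an irreducible unitary representation $\pi$ of $G$, the space $\pi^{K_m}$ is zero or a finite-dimensional simple $\cH_m$-module. We write $\dep(\pi)$ for the least $m\ge0$ for which it is nonzero. It differs from the Moy--Prasad depth by a bounded amount.

The following fact is implicit in Bernstein's proof of uniform admissibility \cite{B}.

\begin{lemma}\label{l:gen}
There is a finite set $\cF\subset G$, independent of $m$, such that $\cH_m$ is generated by the elements $e_m*\delta_h*e_m$ with $h\in K\cup\cF$.
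\end{lemma}
\begin{proof}
Take a maximal split torus whose apartment contains $x$. Let $L$ be its centralizer, and let $LU^+$ and $LU^-$ be opposite minimal parabolic subgroups. The lattice $\La$ is the sum of its intersections with the Lie algebras of $U^+$, $L$ and $U^-$. By \eqref{bch},
\[
K_m=(K_m\cap U^+)(K_m\cap L)(K_m\cap U^-).
\]
In the Cartan decomposition $G=KL^+K$, the monoid $L^+$ is generated by $L\cap K$ and a finite set $\cF$. With the appropriate choice of chamber, conjugation by $z\in L^+$ maps the first two factors above into themselves, and conjugation by $z^{-1}$ maps the third into itself. So $zK_mz'\subset K_mzz'K_m$ for $z,z'\in L^+$, which means that
\[
e_m*\delta_z*e_m*\delta_{z'}*e_m=e_m*\delta_{zz'}*e_m .
\]
As $K$ normalizes $K_m$, the lemma follows.
\end{proof}

\subsection{Frequencies}
Let $\La^*\subset\frg$ be the lattice dual to $\La$, and let $\SS=\La^*\setminus p\La^*$. Suppose $m\ge2d$. By \eqref{bch}, the characters of $K_{m-d}/K_m$ are
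\[
\chi_{m,Y}(\exp Z)=\psi(p^{-m}\ip{Y,Z}),\qquad Y\in\La^*/p^d\La^*.
\]
For a function $a$ on $\La^*/p^d\La^*$ we put
\[
\Op_m(a)=\vol(K_{m-d})^{-1}\sum_{Y\in\La^*/p^d\La^*}a(Y)\,\chi_{m,Y}\,1_{K_{m-d}}\in\cH_m .
\]
This does not change if we increase $d$, as long as $m\ge 2d$. So $\Op_m(a)$ is defined for every locally constant $a$ on $\La^*$ and all large $m$. Orthogonality of characters gives
\[
\Op_m(ab)=\Op_m(a)*\Op_m(b),\qquad \Op_m(\bar a)=\Op_m(a)^*,
\]
\[
\Op_m(1_{\La^*})=e_m,\qquad \Op_m(1_\SS)=e_m-e_{m-1}.
\]

The next lemma is Howe's observation \cite{Howe} that high frequencies in an irreducible representation are nearly nilpotent.

\begin{lemma}\label{l:howe}
Let $P$ be a homogeneous $G$-invariant polynomial of positive degree on $\frg$, with integral coefficients in a basis of $\La^*$. Let $Y\in\La^*$ satisfy $P(Y)\notin p^d\ZZ_p$, and let $a$ be the characteristic function of $Y+p^d\La^*$. If $\pi$ is irreducible and $m\ge\max(2d,\dep(\pi)+d)$, then $\pi(\Op_m(a))=0$.
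\end{lemma}
\begin{proof}
Suppose not. Since $\pi(e_{m-d})\ne0$ and $\pi$ is irreducible, there is $g\in G$ with $e_{m-d}*\delta_{g^{-1}}*\Op_m(a)\ne0$. Then $\chi_{m,Y}$ is trivial on $K_{m-d}\cap gK_{m-d}g^{-1}$, so
\[
Y\in p^d(\La\cap\Ad(g)\La)^*=p^d\La^*+\Ad(g)p^d\La^*.
\]
Hence $Y$ is congruent modulo $p^d\La^*$ to a conjugate of an element of $p^d\La^*$. This forces $P(Y)\in p^d\ZZ_p$.
\end{proof}

\subsection{Phases}
Let $\Omega\subset G$ be open and stable under conjugation, and let $f:\Omega\to\QQ_p$ be a locally analytic class function. Its gradient $\nabla f:\Omega\to\frg$ is defined by
\[
\ip{\nabla f(g),Z}=\frac{d}{dt}f(g\exp tZ)\Big|_{t=0}.
\]
It is equivariant under conjugation. In particular $\Ad(g)$ fixes $\nabla f(g)$.

\begin{defn}
The pair $(\Omega,f)$ is a {\em phase} if $\nabla f$ is an isomorphism of analytic manifolds from $\Omega$ onto an open and closed subset of $\frg$.
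\end{defn}

\sss{Twisted Levi subgroups}
A {\em twisted Levi subgroup} $\bM\subset\bG$ is the centralizer of a semisimple element of $\frg$. It is connected and reductive, and there are finitely many such subgroups up to $G$-conjugacy. Put $M=\bM(\QQ_p)$ and $\fm=\Lie M$. Let $A_M$ be the group of $\QQ_p$-points of the connected center of $\bM$, and let $\fra_M=\Lie A_M$.

An element of $A_M$ or $\fra_M$ is called {\em regular} if its centralizer in $\bG$ is $\bM$. An element at which the distinct weights of the connected center in $V$ take distinct values is regular. Therefore regular elements are dense in $A_M$.

For $r\ge2$, let $\fm_r\subset\fm$ be the set of elements with all eigenvalues in $p^r\overline\ZZ_p$. It is open, closed and $M$-stable, and contains all nilpotent elements. The exponential and logarithm series identify it with the set of elements of $M$ with all eigenvalues in $1+p^r\overline\ZZ_p$.

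The first assertion below is a form of Harish-Chandra's semisimple descent \cite{HC}. The image of $\iota'$ is a thickened orbit; for loop Lie algebras, such sets and their descent to twisted Levi subgroups appear as the polar subsets of \cite{NY}.

\begin{lemma}\label{l:phase}
Let $\gamma\in A_M$ and $S\in\fra_M$ be regular, and let $s\in\QQ_p^\times$. For all large $r$, the maps
\begin{align*}
\iota&:G\times^M\fm_r\to G,&(h,X)&\mapsto h\gamma\exp(X)h^{-1},\\
\iota'&:G\times^M\fm_r\to\frg,&(h,X)&\mapsto\Ad(h)(S+s^{-1}X)
\end{align*}
are injective and \'etale, and the image of $\iota'$ is closed. The formula
\[
f(\iota(h,X))=\ip{S,X}+\frac{1}{2s}\ip{X,X}
\]
defines a phase on the image $\Omega$ of $\iota$, and $\nabla f\circ\iota=\iota'$.
\end{lemma}
\begin{proof}
Take $r$ so large that the discs $\beta+s^{-1}p^r\overline\ZZ_p$, for the distinct eigenvalues $\beta$ of $S$, are disjoint. The elements $Y\in\frg$ whose eigenvalues lie in these discs form a closed set. For such $Y$, let $\rho(Y)$ be the operator which acts by $\beta$ on the generalized eigenspaces of $Y$ with eigenvalue in the disc of $\beta$. The map $\rho$ is continuous and equivariant, and $\rho(Y)$ is a polynomial in the semisimple part of $Y$. Since $S$ is regular,
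\[
\rho(Y)=S\iff Y\in S+s^{-1}\fm_r .
\]
It follows that $\iota'$ is injective with image $\rho^{-1}(\Ad(G)S)$. This image is closed because semisimple orbits are closed. If $\rho(Y)=S$, the generalized kernel of $\ad Y$ centralizes $S$, so $\ad Y$ is invertible on $\frg/\fm$. Hence $\iota'$ is \'etale. The same argument, with the discs $\alpha(1+p^r\overline\ZZ_p)$ around the eigenvalues $\alpha$ of $\gamma$, shows that $\iota$ is injective and \'etale, and that $\Ad(g)-1$ is invertible on $\frg/\fm$ for $g=\gamma\exp X$, $X\in\fm_r$.

As $\Ad(g)$ fixes $\nabla f(g)$, we get $\nabla f(g)\in\fm$. For $Z\in\fm$, the derivative of $\log(\exp X\exp tZ)$ at $t=0$ lies in $Z+[X,\fm]$. The element $S+s^{-1}X$ commutes with $X$, so it is orthogonal to $[X,\fm]$. Thus $\ip{\nabla f(g),Z}=\ip{S+s^{-1}X,Z}$. The Killing form is nondegenerate on $\fm$, so $\nabla f(g)=S+s^{-1}X$.
\end{proof}

\begin{exam}[Gaussian phases]
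For $\bM=\bG$, $\gamma=1$ and $S=0$ we get $f(g)=\ip{\log g,\log g}/2s$ on a neighborhood of the unipotent variety. The corresponding central element plays the role of the unitary group generated by the Casimir operator. These phases suffice for Theorem \ref{th:que}.
\end{exam}

\subsection{The central element attached to a phase}
Fix a phase $(\Omega,f)$. The set $C=(\nabla f)^{-1}(\La^*)$ is compact, open and stable under conjugation by $K$. Put
\[
\theta_m(g)=\psi(p^{-m}f(g))\quad(g\in\Omega),\qquad\zeta_m=\theta_m1_C .
\]

\begin{theorem}\label{th:central}
\begin{enumerate}
\item For all large $m$, the function $\zeta_m$ lies in the center of $\cH_m$.
\item Let $a$ be locally constant on $\La^*$. For all large $m$,
\[
\zeta_m*\Op_m(a)=(a\circ\nabla f)\cdot\zeta_m .
\]
\item Let $g\in C$, let $n$ be sufficiently large, and put $D=\nabla f(gK_n)$ and $y_m=\zeta_m1_{gK_n}$. For all large $m$ we have $y_m^**y_m=\Op_m(b_m)$, where $b_m$ is strictly positive on $D$ and zero elsewhere.
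\end{enumerate}
\end{theorem}
\begin{proof}
Let $C'\subset\Omega$ be compact open and let $d\ge0$. For large $m$ the set $C'$ is bi-invariant under $K_{m-d}$, and
\begin{equation}\label{taylor}
\theta_m(\exp(Z)g)=\theta_m(g\exp Z)=\theta_m(g)\,\psi(p^{-m}\ip{\nabla f(g),Z})
\end{equation}
for $g\in C'$ and $Z\in p^{m-d}\La$. The first equality holds because $f$ is a class function. The second holds because the remainder in Taylor's formula has valuation at least $2(m-d)-O(1)$, uniformly on $C'$. Part (2) follows from \eqref{taylor} with $C'=C$ and orthogonality of characters.

(1) Taking $d=0$ in \eqref{taylor} and averaging over $Z$, we get for large $m$
\begin{equation}\label{cut}
e_m*(\theta_m1_{C'})=(\theta_m1_{C'})*e_m=\theta_m1_{C'\cap C}.
\end{equation}
In particular $\zeta_m\in\cH_m$. It commutes with $\delta_k$ for $k\in K$. Let $h\in\cF$. Applying \eqref{cut} to $hCh^{-1}$ and to $h^{-1}Ch$ gives
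\begin{align*}
e_m*\delta_h*\zeta_m&=e_m*(\theta_m1_{hCh^{-1}})*\delta_h=(\theta_m1_{C\cap hCh^{-1}})*\delta_h,\\
\zeta_m*\delta_h*e_m&=\delta_h*(\theta_m1_{h^{-1}Ch})*e_m=\delta_h*(\theta_m1_{h^{-1}Ch\cap C}).
\end{align*}
The right sides agree, since $\theta_m$ is a class function. Only finitely many sets $C'$ have been used, and they do not depend on $m$. So for large $m$ the element $\zeta_m$ commutes with all the generators in Lemma \ref{l:gen}.

(3) Take $n$ so large that $gK_n\subset C$. The function $y_m^**y_m$ is supported in $K_n$, and for $Z\in p^n\La$ we have
\begin{equation}\label{yy}
(y_m^**y_m)(\exp Z)=\int_{p^n\La}\psi(p^{-m}F(X,Z))\,dX,
\end{equation}
where $F(X,Z)=f(g\exp X\exp Z)-f(g\exp X)$. Near the origin,
\[
F(X,Z)=F(0,Z)+\ip{BX,Z}+Q(X,Z).
\]
Here $B$ is the differential of $\nabla f$ at $g$, which is invertible. The term $Q$ is a convergent power series whose monomials have positive degree in $X$, positive degree in $Z$, and total degree at least three.

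Let $\|\cdot\|$ be the norm with unit ball $\La$. There is $\kappa>0$ such that for each $Z$ some $X_1\in\La\setminus p\La$ satisfies $|\ip{BX_1,Z}|\ge\kappa\|Z\|$. If $n$ is large enough, then
\[
|Q(X,Z)-Q(X',Z)|\le\tfrac12\kappa\,\|X-X'\|\,\|Z\|\qquad(X,X',Z\in p^n\La).
\]
Fix such an $n$, and let $Z\ne0$. For each $X\in p^n\La$, the function $t\mapsto F(X+tX_1,Z)$ on $p^n\ZZ_p$ multiplies all distances by $|\ip{BX_1,Z}|$. It therefore carries the uniform measure to the uniform measure on a disc of radius at least $\kappa\|Z\|p^{-n}$. So \eqref{yy} vanishes when $\kappa\|Z\|p^{-n}>p^{-m}$.

Consequently $y_m^**y_m$ is supported in $K_{m-d}$ for some $d$ independent of $m$. Increase $d$ so that $D$ is a union of cosets of $p^d\La^*$. For large $m$ and $k\in K_{m-d}$, formula \eqref{taylor} gives
\[
(y_m^**y_m)(k)=\int_{gK_n}\chi_{m,\nabla f(g')}(k)\,dg' .
\]
This proves (3), with
\[
b_m(Y)=\vol(K_{m-d})\vol\{g'\in gK_n\mid\nabla f(g')\in Y+p^d\La^*\}.\qedhere
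\]
\end{proof}

We deduce an exact form of Egorov's theorem. Its threshold in $m$ does not depend on the representation.

\begin{cor}\label{c:egorov}
Let $g$, $n$ and $D$ be as in Theorem \ref{th:central}(3). There is $m_0$ with the following property. Let $R$ be a unitary representation of $G$, and let $v$ lie in a subrepresentation which is a multiple of an irreducible one. Let $A$ be a bounded operator such that $A^g=R(g)^{-1}AR(g)$ commutes with $R(K_n)$. Then for $m\ge m_0$ the vector $w=R(\Op_m(1_D))v$ satisfies
\[
\ip{Aw,w}=\ip{A^gw,w}.
\]
\end{cor}
\begin{proof}
We may assume $w\ne0$. By Theorem \ref{th:central}(1) and Schur's lemma, $\zeta_m$ acts by a scalar $c$ on the $K_m$-fixed vectors of the subrepresentation. By (2) and the injectivity of $\nabla f$, we have $y_m=\zeta_m*\Op_m(1_D)$. Hence
\[
R(y_m)w=cw,\qquad R(y_m^**y_m)w=|c|^2w .
\]
By (3), $\ip{R(y_m^**y_m)w,w}>0$, so $c\ne0$. Write $y_m=\delta_g*y'$. Then $y'$ is supported in $K_n$, so $R(y')$ and its adjoint commute with $A^g$. Therefore
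\[
|c|^2\ip{Aw,w}=\ip{A^gR(y')w,R(y')w}=\ip{A^gR(y_m^**y_m)w,w}=|c|^2\ip{A^gw,w}.\qedhere
\]
\end{proof}

\section{Microlocal lifts}

We now attach to a sequence of automorphic vectors a measure which records both position and frequency, and we prove its invariance.

From here on $\bG$ is a simply connected $\QQ$-almost simple group over $\QQ$, and $p$ is a prime such that $G=\bG(\QQ_p)$ is noncompact. Groups over number fields are included by restriction of scalars. We give $\cX=\bG(\QQ)\backslash\bG(\AA)$ its Haar probability measure $dx$, and write $R$ for right translation on $L^2(\cX)$.

\subsection{Construction}\label{ss:constr}
Let $\Pi_j\subset L^2(\cX)$, $j\ge1$, be irreducible subrepresentations of $\bG(\AA)$. They need not be distinct. The restriction of $\Pi_j$ to $G$ is a multiple of its local component $\Pi_{j,p}$. Let $\ph_j\in\Pi_j$ be unit vectors whose level tends to infinity, in the sense that
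\begin{equation}\label{level}
\lim_{j\to\infty}\|R(e_m)\ph_j\|=0\quad\text{for every }m.
\end{equation}
This is weaker than \eqref{above}.

\sss{The limit Hilbert space}
Fix a nonprincipal ultrafilter $\omega$ on the indices $j$. Bounded operators on $L^2(\cX)$ act termwise on its Hilbert space ultrapower. Let $\cV$ be the common kernel in the ultrapower of all the $R(e_m)$. By \eqref{level}, the sequence $(\ph_j)$ defines a unit vector $\ph\in\cV$.

For a locally constant function $a$ on $\SS$, extended by zero to $\La^*$, put
\[
\Op(a)=\sum_{m\ge m_0}R(\Op_m(a)),
\]
with $m_0$ large. The summands act on the mutually orthogonal images of the projections $R(e_m-e_{m-1})$, so $\|\Op(a)\|\le\sup|a|$. The action of $\Op(a)$ on $\cV$ does not depend on $m_0$, and $a\mapsto\Op(a)$ extends to a unital $*$-representation of $C(\SS)$ on $\cV$.

Let $\cD\subset C_c(\cX)$ be the algebra of functions that are invariant under some open subgroup of $G$. It is dense in $C_0(\cX)$. Multiplication by $\Psi\in\cD$ commutes with $R(e_m)$ and $R(\Op_m(a))$ for large $m$. So it preserves $\cV$ and commutes there with $\Op(a)$.

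We obtain a $*$-representation of $C_0(\cX\times\SS)$ on $\cV$, hence a projection-valued Borel measure $E$ on $\cX\times\SS$. We allow $E(\cX\times\SS)$ to be smaller than the identity. For a prime $\ell\ne p$, the group $\bG(\QQ_\ell)$ acts on $\cV$ by unitary operators that commute with every $\Op(a)$. Thus
\begin{equation}\label{cov}
R(h)E(\cB)R(h)^{-1}=E(\cB h^{-1}),\qquad h\in\bG(\QQ_\ell),
\end{equation}
where $h$ acts on the first factor of $\cX\times\SS$.

\begin{defn}
The {\em microlocal lift} of $(\ph_j)$ along $\omega$ is the measure $\nu(\cB)=\|E(\cB)\ph\|^2$ on $\cX\times\SS$. Explicitly,
\begin{equation}\label{nu}
\nu(\Psi\otimes a)=\lim_\omega\sum_{m\ge m_0}\ip{\Psi\cdot R(\Op_m(a))\ph_j,\ph_j}.
\end{equation}
\end{defn}

The image of $\nu$ in $\cX$ is the weak-$*$ limit of $|\ph_j|^2dx$ along $\omega$. Let $\sigma$ be the image of $\nu$ in $\SS$. Disintegration gives probability measures $\nu_Y$ on $\cX$, defined for $\sigma$-almost all $Y$, and
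\begin{equation}\label{disint}
\lim_\omega|\ph_j|^2dx=\int_\SS\nu_Y\,d\sigma(Y).
\end{equation}

\begin{lemma}\label{l:nilp}
If \eqref{above} holds, then $\sigma$ is supported on nilpotent elements.
\end{lemma}
\begin{proof}
Let $Y\in\SS$ be non-nilpotent. Some homogeneous invariant polynomial of positive degree does not vanish at $Y$, so we can choose $P$, $d$ and $a$ as in Lemma \ref{l:howe}. That lemma gives $\Op(a)\ph_j=\Op(a)R(e_{\dep(\Pi_{j,p})+d})\ph_j$, which tends to zero. Hence $\sigma(Y+p^d\La^*)=0$.
\end{proof}

\subsection{Invariance}
For $Y\in\frg$ with Jordan decomposition $Y_s+Y_n$, let $M$ be the centralizer of $Y_s$, and put
\[
A_Y=A_M,\qquad U_Y=\exp(\QQ_pY_n).
\]

\begin{theorem}\label{th:lift}
Assume \eqref{level}. For $\sigma$-almost every $Y$, the measure $\nu_Y$ is invariant under $A_YU_Y$.
\end{theorem}
\begin{proof}
We first treat a single phase $(\Omega,f)$. For $Y\in\SS\cap\nabla f(\Omega)$ put $g(Y)=(\nabla f)^{-1}(Y)$. We claim that $\nu_Y$ is invariant under $g(Y)$ for almost every such $Y$.

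Let $\Psi\in\cD$, and write $\Psi^g(x)=\Psi(xg^{-1})$. Let $g\in(\nabla f)^{-1}(\SS)$. Take $n$ so large that Corollary \ref{c:egorov} applies, that $D=\nabla f(gK_n)$ lies in $\SS$, and that $\Psi^g$ is $K_n$-invariant. Then $\Psi^{g(Y)}=\Psi^g$ for $Y\in D$. For large $m$ the projection $R(\Op_m(1_D))$ commutes with $\Psi$ and $\Psi^g$. The corollary therefore gives
\[
\ip{\Psi\cdot R(\Op_m(1_D))\ph_j,\ph_j}=\ip{\Psi^g\cdot R(\Op_m(1_D))\ph_j,\ph_j}
\]
for all $j$ and all $m\ge m_0$, with $m_0$ independent of $j$. By \eqref{nu},
\[
\int_D\nu_Y(\Psi)\,d\sigma(Y)=\int_D\nu_Y(\Psi^{g(Y)})\,d\sigma(Y).
\]
Two cosets of the form $gK_n$ are nested or disjoint. So every compact open subset of $\SS\cap\nabla f(\Omega)$ is a finite disjoint union of sets $D$ as above, and the two integrands agree almost everywhere. Letting $\Psi$ run over a countable dense set proves the claim.

Next we choose countably many phases. Let $M$ run over representatives of the conjugacy classes of twisted Levi subgroups. Let $\gamma$ run over a countable dense set of regular elements of $A_M$, let $s$ run over $\QQ^\times$, and let $r_0$ run over the integers $\ge2$. For each regular $S\in\fra_M$ choose $r\ge r_0$ such that Lemma \ref{l:phase} applies to $(M,\gamma,S,s,r)$. The open sets $S+s^{-1}(\fra_M\cap\fm_r)$ cover the regular elements of $\fra_M$, and we keep a countable subcover. Outside a single null set of $Y$, the claim holds for all the resulting phases.

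Take $Y$ outside this null set. Write $Y=\Ad(h)(S'+Y')$, with $M$ one of our representatives, $S'\in\fra_M$ regular and $Y'\in\fm$ nilpotent. For each $(\gamma,s,r_0)$, one of the chosen pairs $(S,r)$ satisfies $X_0=s(S'-S)\in\fra_M\cap\fm_r$. Then $Y=\iota'(h,X_0+sY')$, so $\nu_Y$ is invariant under
\[
h\gamma\exp(X_0)h^{-1}\cdot\exp(sY_n).
\]
As $r_0\to\infty$ we have $X_0\to0$. The stabilizer of $\nu_Y$ is closed, so it contains all the elements $h\gamma h^{-1}\exp(sY_n)$. These are dense in $A_YU_Y$.
\end{proof}

\subsection{The case of $\SL_2$}
Suppose $G=\SL_2(\QQ_p)$. A frequency $Y\in\SS$ falls into one of three classes.
\begin{enumerate}
\item If $Y$ is nilpotent, then $\nu_Y$ is invariant under a horocycle subgroup. This is the situation behind the depth aspect of \cite{NPS}: a newvector of conductor $p^c$ for $\PGL_2(\QQ_p)$ has level $c$, while its representation has depth at most $c/2+O(1)$.
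\item If $Y$ is split semisimple, then $\nu_Y$ is invariant under a split torus. This is the kind of invariance proved in \cite{N} for particular vectors in the principal series.
\item If $Y$ is elliptic, then $A_Y$ is a compact torus and $U_Y$ is trivial.
\end{enumerate}

\section{Equidistribution}

We keep the notation of \S\ref{ss:constr}. After stating the results, we use Hecke operators at large primes to show that the frequency is almost never rationally degenerate, and then apply Ratner's theorem.

\subsection{Statements}
Fix a model of $\bG$ over $\ZZ$. We shall assume one of the following conditions.
\begin{itemize}
\item[(T)] For all primes $\ell$ outside a finite set independent of $j$, the vector $\ph_j$ is fixed by $\bG(\ZZ_\ell)$ and $\Pi_{j,\ell}$ is tempered.
\item[(N)] No proper $\QQ$-subgroup of $\bG$ has a nontrivial unipotent $\QQ_p$-point.
\end{itemize}

\begin{theorem}\label{th:haar}
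Assume \eqref{level}, and assume {\rm(T)} or {\rm(N)}. Then $\nu_Y=dx$ for $\sigma$-almost every $Y$ that is not semisimple.
\end{theorem}

The proof is completed in \S\ref{ss:ratner}.

\begin{theorem}\label{th:que}
Assume \eqref{above}, and assume {\rm(T)} or {\rm(N)}. Then every weak-$*$ limit of $|\ph_j|^2dx$ has the form $c\,dx$ with $0\le c\le1$. If $\bG$ is anisotropic over $\QQ$, then $|\ph_j|^2dx$ converges to $dx$.
\end{theorem}
\begin{proof}
Pass to a convergent subsequence and form its microlocal lift. By Lemma \ref{l:nilp}, $\sigma$-almost every $Y$ is nilpotent, and it is nonzero because it lies in $\SS$. By Theorem \ref{th:haar} and \eqref{disint}, the limit is $\sigma(\SS)\,dx$. If $\bG$ is anisotropic, then $\cX$ is compact and $\sigma(\SS)=1$.
\end{proof}

\begin{cor}
Let $\bG$ be anisotropic, and let $\Pi=\Pi_p\,\widehat\otimes\,\Pi^p\subset L^2(\cX)$ be irreducible and tempered at almost all primes. Let $V^p\subset\Pi^p$ be a finite-dimensional space fixed by $\bG(\ZZ_\ell)$ for almost all $\ell$. Then $|\ph_j|^2dx\to dx$ for every orthonormal sequence $(\ph_j)$ in $\Pi_p\otimes V^p$.
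\end{cor}
\begin{proof}
Each $R(e_m)$ has finite rank on $\Pi_p\otimes V^p$, so \eqref{above} holds.
\end{proof}

\begin{exam}
The temperedness in (T) is known, for instance, for the representations of a definite special unitary group that come by restriction from representations of the unitary group with cuspidal base change \cite{Shin,Cl}. Condition (N) holds for $\SL_1(D)$ when $D$ is a central division algebra of prime degree over $\QQ$, because its proper connected subgroups are tori \cite{GG}. In that case Theorem \ref{th:que} has no hypothesis away from $p$.
\end{exam}

\subsection{Tempered spherical vectors}
The next lemma says that a tempered spherical eigenvector cannot be square integrable along an orbit of $\bG(\QQ_\ell)$ in a linear representation, unless it vanishes on the integral part of the orbit. The proof uses the local structure theorem of Brion, Luna and Vust \cite{BLV}, in the form given by Knop \cite{K}. It also uses the principle, familiar from the relative Casselman criterion \cite{KT}, that unitary exponents are incompatible with square integrability.

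\begin{lemma}\label{l:temp}
Let $W$ be a finite-dimensional representation of $\bG$ over $\QQ$, and let $w\in W$ be a vector that is not fixed by $\bG$. There are infinitely many primes $\ell$ with the following property.

Let $\bG(\QQ_\ell)$ act by unitary operators on a Hilbert space, not necessarily continuously. Let $E'$ be a projection-valued Borel measure on $W\otimes\QQ_\ell$ with $hE'(\cB)h^{-1}=E'(h\cB)$. Let $v$ be a $\bG(\ZZ_\ell)$-fixed vector such that $h\mapsto\ip{hv,v}$ is a tempered zonal spherical function. Then
\[
E'(\QQ_\ell^\times\cdot\bG(\ZZ_\ell)w)\,v=0 .
\]
\end{lemma}
\begin{proof}
Let $k$ be a number field splitting $\bG$. Some nontrivial irreducible summand of $W^*\otimes k$ does not vanish at $w$, and it is spanned by the translates of a highest weight vector. So there are a Borel subgroup $B$ over $k$ and a $B$-eigenvector $\eta\in W^*\otimes k$, of weight $\lambda\ne0$, with $\eta(w)\ne0$.

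Fix a maximal torus in $B$. Let $P=LN$ be the stabilizer of the line $k\eta$, with its standard Levi decomposition. The roots $\alpha$ of $N$ are those with $\ip{\lambda,\alpha^\vee}>0$. On the open set $W_\eta=\{\eta\ne0\}$ consider the map
\[
W_\eta\to(\Lie\bG)^*,\qquad x\mapsto\bigl(Z\mapsto(Z\eta)(x)/\eta(x)\bigr).
\]
It is $N$-equivariant and invariant under scalars. It takes values in the affine space $d\lambda+(\Lie P)^\perp$, on which $N$ acts simply transitively. We thus get a morphism $\mathbf n:W_\eta\to N$ such that $\mathbf n(cnx)=n\,\mathbf n(x)$ for $n\in N$ and nonzero scalars $c$.

Let $\ell$ be a prime that splits completely in $k$, and embed $k$ in $\QQ_\ell$. Excluding finitely many $\ell$, we may assume that $\bG$ is split reductive over $\ZZ_\ell$, that all the objects above are defined over $\ZZ_\ell$, and that $\eta(w)$ is a unit. We show that such an $\ell$ has the required property.

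Let $I\subset\bG(\ZZ_\ell)$ be the preimage of $B(\mathbb F_\ell)$, and let $N_0=N(\ZZ_\ell)$. For $c\in\QQ_\ell^\times$ put $\cB_c=c\,\ZZ_\ell^\times Iw$. Countably many $\bG(\ZZ_\ell)$-translates of the sets $\cB_c$ cover $\QQ_\ell^\times\bG(\ZZ_\ell)w$. It is therefore enough to show that the $I$-fixed vector $u=E'(\cB_c)v$ is zero.

The form $\eta$ takes unit values on $Iw$. So on $\cB_c$ we have $|\eta|=|c|$ and $\mathbf n\in N_0$. Hence the sets $n\cB_c$, for $n\in N(\QQ_\ell)/N_0$, are pairwise disjoint, and $|\eta|=|c|$ on each of them.

Let $\mu$ be the sum of the coroots of $N$, and let $a=\mu(\ell)$. The element $a$ is central in $L$, it contracts $N_0$, and $|\lambda(a)|<1$. Put $\Delta=[N_0:aN_0a^{-1}]$. Write $e_I$ and $e_{N_0}$ for the averaging operators, which are finite sums on smooth vectors. By the Iwahori factorization of $I$, the operator $T=\Delta^{1/2}e_Ia$ agrees with $\Delta^{1/2}e_{N_0}a$ on $I$-fixed vectors. Thus
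\[
T^iu=\Delta^{-i/2}\,a^i\sum_{n\in a^{-i}N_0a^i/N_0}nu\qquad(i\ge0).
\]
The $\Delta^i$ summands are orthogonal, so $\|T^iu\|=\|u\|$. Moreover $T^iu$ lies in the image of $E'(\{|\eta|=|c|\,|\lambda(a)|^{-i}\})$. So the vectors $T^iu$ are mutually orthogonal, and
\begin{equation}\label{decay}
\lim_{i\to\infty}\ip{T^iu,v}=0 .
\end{equation}

The translates of $v$ span an irreducible tempered spherical representation $\tau$. It is a constituent of a principal series induced from a unitary unramified character. By \cite[Propositions 2.4 and 2.5]{Cas}, the projection of $\tau^I$ to the Jacquet module with respect to $B$ is injective and carries $e_Ia$ to the action of $a$. The exponents of this Jacquet module are $\delta_B^{1/2}$ times unitary characters, and $\delta_B(a)=\Delta^{-1}$. So all eigenvalues of $T$ on the finite-dimensional space $\tau^I$ have absolute value one.

The orthogonal projection $u'$ of $u$ to the closure of $\tau$ lies in $\tau^I$, and $\ip{T^iu,v}=\ip{T^iu',v}$. This sequence is therefore a finite sum of terms $q(i)z^i$, valid for all $i\ge0$, with $q$ a polynomial and $|z|=1$. Such a sequence tends to zero only if it vanishes identically. By \eqref{decay}, its initial term $\ip{u,v}=\|u\|^2$ is zero.
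\end{proof}

\subsection{Rational subspaces}
For $g\in\bG(\AA)$ and $Y\in\SS$, let $\frw(g,Y)$ be the smallest $\QQ$-subspace of $\Lie\bG$ whose $\QQ_p$-span contains $\Ad(g_p)Y_n$. For $\xi\in\bG(\QQ)$ we have $\frw(\xi g,Y)=\Ad(\xi)\frw(g,Y)$. We call a point $(\bG(\QQ)g,Y)$ of $\cX\times\SS$ {\em degenerate} if $\frw(g,Y)$ is neither $0$ nor $\Lie\bG$.

\begin{lemma}\label{l:deg}
Assume \eqref{level} and {\rm(T)}. Then the set of degenerate points is $\nu$-null.
\end{lemma}
\begin{proof}
There are countably many $\QQ$-subspaces. So we fix a nonzero proper subspace $\frw$, of dimension $r$ say, and show that the image $\cB$ of $\{(g,Y)\mid\frw(g,Y)=\frw\}$ in $\cX\times\SS$ is null. The set $\cB$ is Borel, and it is stable under $\bG(\QQ_\ell)$ for $\ell\ne p$.

Let $W=\Sym^2(\bigwedge^r\Lie\bG)$, and let $w\in W$ be the square of a generator of $\bigwedge^r\frw$. Since $\Lie\bG$ is simple over $\QQ$, the vector $w$ is not fixed by $\bG$. An element of $\bG(\QQ)$ that stabilizes $\frw$ multiplies $w$ by a positive rational number. So a point of $\cB$, represented by $(g,Y)$ with $\frw(g,Y)=\frw$, determines the adelic vector $g^{-1}w$ up to $\QQ_{>0}$.

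Fix a lattice in $W$ and a norm on $W\otimes\RR$. Given $\ell\ne p$, exactly one positive rational multiple of $g^{-1}w$ is primitive at every prime other than $\ell$ and has real norm in $[1,\ell)$. Taking its component at $\ell$ defines a Borel map
\[
\beta_\ell:\cB\to W\otimes\QQ_\ell .
\]
The normalization does not involve $g_\ell$, so $\beta_\ell(xh,Y)=h^{-1}\beta_\ell(x,Y)$ for $h\in\bG(\QQ_\ell)$. By \eqref{cov}, the measure $E'=E\circ\beta_\ell^{-1}$ has the covariance required in Lemma \ref{l:temp}.

For almost all $\ell$, the function $\ip{R(h)\ph,\ph}=\lim_\omega\ip{R(h)\ph_j,\ph_j}$ on $\bG(\QQ_\ell)$ is a limit of tempered zonal spherical functions, by (T). It is itself one, because the unitary unramified characters form a compact set. Lemma \ref{l:temp} now shows that
\[
\nu\bigl(\beta_\ell^{-1}(\QQ_\ell^\times\bG(\ZZ_\ell)w)\bigr)=0
\]
for infinitely many $\ell$. These null sets cover $\cB$, since any $g\in\bG(\AA)$ has $g_\ell\in\bG(\ZZ_\ell)$ for almost all $\ell$.
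\end{proof}

\subsection{Unipotent flows}\label{ss:ratner}

\sss{Recollections}\label{sss:rec}
Let $K^p$ be a compact open subgroup of the finite adelic points of $\bG$ away from $p$. Put $\Gamma=\bG(\QQ)\cap K^p$ and $G'=\bG(\RR)\times G$. Let $G^+\subset G$ be the subgroup generated by the one-parameter unipotent subgroups. It is the product of the noncompact almost simple factors of $G$ \cite[Theorem 7.6]{PR}. By strong approximation \cite[Theorem 7.12]{PR}, we have $\cX/K^p=\Gamma\backslash G'$, and $\Gamma G^+$ is dense in $G'$.

We use the theorem of Ratner \cite{Ra} and Margulis--Tomanov \cite{MaT}, in the arithmetic form of \cite[Theorem 2]{To}. Let $U\subset G$ be a one-parameter unipotent subgroup, and let $\mu$ be a $U$-invariant ergodic probability measure on $\Gamma\backslash G'$. Then there are a $\QQ$-subgroup $\bH\subset\bG$, a subgroup $H'$ of finite index in $\bH(\RR)\times\bH(\QQ_p)$, and $g\in G'$, such that $U\subset g^{-1}H'g$ and $\mu$ is the $g^{-1}H'g$-invariant measure on the closed orbit $\Gamma\backslash\Gamma H'g$.

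\begin{proof}[Proof of Theorem \ref{th:haar}]
Let $Y$ satisfy $Y_n\ne0$. By Theorem \ref{th:lift} we may assume that $\nu_Y$ is $U_Y$-invariant. Under (T), by Lemma \ref{l:deg}, we may also assume that $\nu_Y$ gives no mass to the set of $x$ for which $(x,Y)$ is degenerate. This set is $K^p$-stable.

Let $\mu$ be a $U_Y$-ergodic component of the image of $\nu_Y$ in $\Gamma\backslash G'$, and let $\bH$, $H'$, $g$ be as in \S\ref{sss:rec}. For every $h\in H'$ we have $\Ad(h_pg_p)Y_n\in\Lie\bH\otimes\QQ_p$. So if $\bH\ne\bG$, then $\mu$ is carried by degenerate points. Under (T) it follows that $\bH=\bG$ for almost every component. Under (N) this is automatic.

If $\bH=\bG$, then $\mu$ is invariant under a subgroup of finite index in $G'$. Such a subgroup contains $G^+$, because one-parameter unipotent subgroups are divisible. Lift $\mu$ to a measure on $G'$ that is left $\Gamma$-invariant and right $G^+$-invariant. As $G^+$ is a unimodular direct factor of $G'$, the lift is also left $G^+$-invariant. By the density of $\Gamma G^+$, it is a Haar measure.

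Thus the image of $\nu_Y$ in $\cX/K^p$ is the Haar probability measure. Since $K^p$ is arbitrary, $\nu_Y=dx$.
\end{proof}

\begin{remark}
Theorem \ref{th:haar} reduces the depth aspect of quantum unique ergodicity, for tempered representations on compact quotients, to semisimple frequencies. When $A_Y$ is noncompact, Theorem \ref{th:lift} supplies the diagonal invariance from which the arguments of \cite{Lin}, \cite{SV2} and \cite{N} begin. Completing them would require entropy bounds and a measure classification for $A_Y$, which we do not address. When $A_Y$ is compact, our method gives no equidistribution.
\end{remark}

\end{document}
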